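\documentclass[reqno]{amsart}
\usepackage[left=2.5cm, right=2.5cm, bottom=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\renewcommand{\d}{\text{\rm d}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Eigenvalue clustering and the excess of cages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in each fixed degree $d\geq 3$, the order of a smallest regular graph of girth $g$ exceeds the Moore bound by an amount which is unbounded, and in fact almost exponential in $g$ for almost all even $g$. For instance, the excess is at least $\exp(c\,g/\log g)$ for every large multiple $g$ of $10$. The eigenvalues of a graph with small excess form narrow clusters, and a discriminant inequality bounds the excess in terms of their pair correlation. Eigenvalues of very large multiplicity, which escape this inequality, are controlled by Diophantine approximation in a cyclotomic field.
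\end{abstract}

\maketitle

\section{Introduction}
The classical work of Feit and Higman \cite{FH} and of Singleton \cite{Si} showed that the simplest lower bound for the order of a regular graph of even girth, known as the Moore bound, is not attained when the degree is at least $3$ and the girth exceeds $12$. Their method was to compute the eigenvalues of a hypothetical extremal graph and to check that the multiplicities cannot all be integers. It is natural to ask by how much the bound fails. The same method was later used to exclude graphs with a few additional vertices, for example in \cite{BaI, BI, F}, but it depends on an almost complete knowledge of the spectrum, which is lost as more vertices are allowed.

In this work we only locate the eigenvalues approximately. They gather in narrow clusters of unequal sizes, and consequently there are more close pairs than a collection of distinct algebraic integers can accommodate. The main difficulty is that the eigenvalues need not be distinct. We overcome it by attaching cyclotomic integers to the eigenvalues of large multiplicity, and by estimating the dimension of their span in two different ways.

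As a consequence, we answer affirmatively the question of whether the excess over the Moore bound is unbounded in each fixed degree, with a lower bound that is almost exponential in the girth.

\subsubsection{Notation}
The degree $d\geq 3$ is fixed throughout, and $q:=d-1$. Graphs are finite and simple. Their eigenvalues are those of the adjacency matrix, and are counted with multiplicity. We write $\varphi$ for Euler's function, $\tau$ for the divisor function, and $U_k:=(\Z/k\Z)^\times$. Implied constants may depend on $d$, and on the parameters $b$ and $\eps$ when these are present. We will often use the Kesten--McKay density \cite{K, McK}, in the normalization
\begin{equation}\label{eq:rho}
\rho(\theta):=\frac{2q(q+1)\sin^2\theta}{(q+1)^2-4q\cos^2\theta}=1-(q-1)\sum_{l\geq 1}q^{-l}\cos 2l\theta .
\end{equation}
Note that $0\leq \rho(\theta)\leq 12\sin^2\theta$.

\subsection{The cage problem}
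A $d$-regular graph of girth at least $g=2k$ has at least
\begin{equation*}
M=M(d,g):=2\,(1+q+\cdots+q^{k-1})
\end{equation*}
vertices, as one sees by exploring the graph from an edge. If it has $n$ vertices, its \emph{excess} is $e:=n-M$. We denote by $e(d,g)$ the least excess of such a graph. Regular graphs of smallest order for their degree and girth are called cages, and we refer to \cite{EJ} for a survey. The best general constructions \cite{LUW, LPS} have roughly $M^{3/2}$ vertices when $g$ is large.

Much less is known about lower bounds. By \cite{FH, Si}, one has $e(d,g)>0$ for even $g>12$. Biggs and Ito \cite{BI} proved that a graph of even girth with $e\leq d-2$ is bipartite, and that $e=2$ is impossible when $g\geq 8$. Excess $4$ was ruled out for various families of parameters in \cite{F, JFJ}. For vertex-transitive graphs, unboundedness of the excess was obtained by Biggs \cite{B} in odd degree, with a bound linear in $g$ along a sequence of girths, and was studied further by Filipovski and Jajcay \cite{FJ}. Without a symmetry assumption, we are not aware of a published lower bound for $e(d,g)$ that is unbounded for a fixed $d$. The analogous question for graphs of given diameter was raised by Bermond and Bollob\'as \cite{BB}.

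\subsection{Bounds for the excess}
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\geq 3$, and let $b$ be an integer with $b=5$ or $b\geq 7$. There is a constant $c=c(d,b)>0$ such that
\begin{equation*}
e(d,g)\geq \exp\left(\frac{c\,g}{\log g}\right)
\end{equation*}
for all sufficiently large $g$ divisible by $2b$.
\end{theorem}

In terms of the Moore bound, this says that the excess is at least $M^{c'/\log\log M}$. The condition on $b$ is equivalent to $\varphi(b)\geq 4$. Letting $b$ vary, we reach almost every even girth.

\begin{corollary}\label{cor:almostall}
Let $d\geq 3$, and let $\omega(g)$ be any positive function tending to infinity. For all even $g$ outside a set of density zero, one has
\begin{equation*}
e(d,g)\geq \exp\left(\frac{g}{\om(g)\log g}\right).
\end{equation*}
\end{corollary}

\begin{remark}
These results do not cover odd girth, nor every even girth: twice a large prime, for example, is left out. They also do not decide whether the Moore bound can be improved by a constant factor.
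\end{remark}

In the next two subsections, we state the results from which Theorem \ref{thm:main} is derived.

\subsection{Bounds via pair correlation}
Since only graphs of small excess are of interest, we work under the following hypothesis.
\smallbreak
\noindent\textit{Assumption} (A). The integer $k$ is sufficiently large, and $G$ is a $d$-regular graph of girth at least $2k$ with $n=M(d,2k)+e$ vertices, where $e\leq q^{k/2}$.
\smallbreak
For $0\leq j\leq k$, set $\theta_j:=\pi j/k$ and $x_j:=2\cos\theta_j$, so that
\begin{equation}\label{eq:gaps}
x_j-x_{j+1}\geq 4\sin^2\frac{\pi}{2k}\geq \frac{4}{k^2}\qquad (0\leq j<k).
\end{equation}
Define
\begin{equation*}
w:=k^2\sqrt{\frac{e+1}{n}},
\end{equation*}
which under (A) is exponentially small in $k$. For $1\leq j\leq k-1$, the $j$-th \emph{cluster} consists of the eigenvalues $\lambda$ with $|\lambda/\sqrt q-x_j|\leq w$, and we let $N_j$ be its size. The clusters are disjoint by \eqref{eq:gaps}. An eigenvalue which lies in none of them will be called \emph{stray}.

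\begin{lemma}\label{lem:clusters}
Under \textup{(A)}, there are $O(n/k^4)$ stray eigenvalues and, uniformly for $1\leq j\leq k-1$,
\begin{equation}\label{eq:Nj}
N_j=\frac nk\,\rho(\theta_j)+O\left(\frac{n}{k^2}\right).
\end{equation}
\end{lemma}

This is a stability version of the spectral proof of the Moore bound. It uses the extremal polynomial in the linear programming formulation of that bound, for which see Nozaki \cite{N}.

Given $\nu>0$, consider the eigenvalues of multiplicity at most $\nu$. Suppose that there are $L$ of them, of which $L_j$ lie in the $j$-th cluster. Their pair correlation at the scale of the clusters is measured by
\begin{equation*}
\Phi:=\frac{k}{L^2}\sum_{j=1}^{k-1}L_j^2 .
\end{equation*}
This is close to $1$ when they are evenly shared among the clusters. Any larger value forces a large excess.

\begin{theorem}\label{thm:pair}
Under \textup{(A)}, if $L\geq n/k$, then
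\begin{equation*}
\log(e+1)\geq \left(1-\frac1\Phi\right)k\log q-O\left(\log k+\frac{\nu k^2}{L}\right).
\end{equation*}
\end{theorem}

The proof rests on the integrality of discriminants. The use of this fact to constrain the distribution of algebraic integers goes back to Schur \cite{Sc}; see \cite{Se, Sm} for its modern form. By Lemma \ref{lem:clusters}, every multiplicity is $O(n/k)$. If this order of magnitude is not reached, Theorem \ref{thm:pair} already gives a power of $M$, with no arithmetic condition on $k$.

\begin{corollary}\label{cor:power}
Consider a sequence of $d$-regular graphs of even girth $g\to\infty$ in which the largest eigenvalue multiplicity is $o(n/g)$. Then
\begin{equation*}
e\geq M^{\frac{d-2}{3d-2}-o(1)}.
\end{equation*}
\end{corollary}

\subsection{Eigenvalues of large multiplicity}
We call an eigenvalue \emph{heavy} if its multiplicity exceeds $n/k^2$, and \emph{light} otherwise. Let $\mathcal P$ be the set of minimal polynomials over $\Q$ of the heavy eigenvalues. Conjugate eigenvalues have the same multiplicity, so all roots of a polynomial $P\in\mathcal P$ are heavy, and $\deg P<k^2$. By Lemma \ref{lem:clusters}, no heavy eigenvalue $\lambda$ is stray, and we write $j(\lambda)$ for the index of its cluster. For $P\in\mathcal P$ and $m\in\Z$, define
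\begin{equation*}
\xi_P(m):=\sum_{P(\lambda)=0}2\cos\frac{2\pi m\,j(\lambda)}{k},
\end{equation*}
where each root of $P$ is counted once. This is an algebraic integer in the field $\Q(\cos\frac{2\pi}{k})$, which has degree
\begin{equation*}
D:=\varphi(k)/2.
\end{equation*}
Its conjugates are the numbers $\xi_P(am)$ with $a\in U_k$, and they have modulus at most $2k^2$. For $0<\eps<1$, set
\begin{equation*}
\mathcal W_\eps:=\operatorname{span}_\Q\big\{\xi_P(m):\ P\in\mathcal P,\ 1\leq m\leq (1-\eps)k/2\big\}.
\end{equation*}

When the excess is small, the generators of $\mathcal W_\eps$ have a long sequence of good rational approximations with common denominators. This limits the number of them that can be linearly independent.

\begin{theorem}\label{thm:upper}
Fix $0<\eps<1$. There is a constant $c_\eps>0$ such that, under \textup{(A)}, the inequality $\log(e+1)\leq c_\eps\, k/\log k$ implies
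\begin{equation*}
\dim_\Q\mathcal W_\eps\leq \left(1-\frac\eps3\right)D.
\end{equation*}
\end{theorem}

On the other hand, if most eigenvalues are heavy, then \eqref{eq:Nj} gives enough information on the conjugates to bound the dimension from below. This is the only point where a divisor of $k$ is needed.

\begin{theorem}\label{thm:lower}
Fix a positive integer $b$ with $\varphi(b)\geq 4$, and let $\eps=1/(2b)$. There is a constant $\eta=\eta(d,b)\in(0,1)$ such that, under \textup{(A)}, if $b$ divides $k$ and at most $\eta n$ eigenvalues are light, then
\begin{equation*}
\dim_\Q\mathcal W_\eps> \left(1-\frac\eps3\right)D.
\end{equation*}
\end{theorem}

\section{Pair Correlation Bounds}
In this section, $x=\lambda/\sqrt q$ denotes a normalized eigenvalue, and sums over $x$ are taken with multiplicity.

\subsection{Proof of Lemma \ref{lem:clusters}}
Let $A$ be the adjacency matrix of $G$. A closed walk of length less than $2k$ lifts to a closed walk in the $d$-regular tree. By the description of the spectral measure of the tree \cite{K, McK}, we therefore have
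\begin{equation}\label{eq:trace}
\sum_x f(x)=\frac n\pi\int_0^\pi f(2\cos\theta)\,\rho(\theta)\,\d\theta
\end{equation}
for every polynomial $f$ of degree at most $2k-1$.

Define $H_0=1$, $H_1=\lambda$ and $H_{r+1}=\lambda H_r-qH_{r-1}$. As is standard \cite{Si}, the entries of $H_r(A)$ count the non-backtracking walks of lengths $r,r-2,r-4,\ldots$ between two vertices. Put $H:=H_{k-1}$. The recurrence gives $H(d)=M/2$ and
\begin{equation*}
H(\lambda)=q^{(k-1)/2}\,V(x),\qquad\text{where}\qquad V(2\cos\theta)=\frac{\sin k\theta}{\sin\theta}.
\end{equation*}
The zeros of $V$ are $x_1,\ldots,x_{k-1}$. By the girth condition, $H(A)$ is a symmetric matrix of zeros and ones with row sums $M/2$, so $\operatorname{tr}H(A)^2=nM/2$. Also $\operatorname{tr}AH(A)^2=0$, by \eqref{eq:trace} applied to an odd polynomial of degree $2k-1$. Hence the sum of the non-negative numbers $(\lambda+d)H(\lambda)^2$ over all eigenvalues is $dnM/2$. Removing one term with $\lambda=d$ leaves
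\begin{equation*}
\frac{dnM}{2}-2d\left(\frac M2\right)^2=\frac{dMe}{2}.
\end{equation*}
If $|x|<2.1$, then $\lambda\neq d$ and $\lambda+d\geq d/100$, because $\sqrt q/d\leq\sqrt2/3$. Since $M/2\leq 2q^{k-1}$, we obtain
\begin{equation}\label{eq:twosums}
\sum_x V(x)^2\leq 2n\qquad\text{and}\qquad \sum_{|x|<2.1}V(x)^2\leq 200\,e.
\end{equation}

We first count the stray eigenvalues. For $z\geq 1$ we have $V(z+z^{-1})=z^{k-1}+z^{k-3}+\cdots+z^{1-k}$. Thus $|V(x)|\geq (4/3)^{k-1}$ when $|x|\geq 2.1$, and there are $O(n/k^4)$ such eigenvalues by \eqref{eq:twosums}. Now suppose that $|V(x)|\leq w$. Then $x=2\cos\theta$ with $0<\theta<\pi$. If $\theta_j$ is nearest to $\theta$ among $\theta_0,\ldots,\theta_k$, then
\begin{equation*}
|V(x)|\geq \frac{2k}{\pi}\,\frac{|\theta-\theta_j|}{\sin\theta}.
\end{equation*}
This excludes $j=0$ and $j=k$, and it gives $|x-x_j|\leq 2|\theta-\theta_j|\leq w$. Every stray eigenvalue therefore satisfies $|V(x)|>w$. By \eqref{eq:twosums}, at most $200e/w^2\leq 200n/k^4$ of them have $|x|<2.1$, which proves the first assertion.

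To prove \eqref{eq:Nj}, we apply \eqref{eq:trace} to the square of
\begin{equation*}
\ell_j(x):=\frac{V(x)}{V'(x_j)(x-x_j)}=\prod_{\substack{1\leq i\leq k-1\\ i\neq j}}\left(1+\frac{x-x_j}{x_j-x_i}\right),
\qquad\text{noting that}\qquad |V'(x_j)|=\frac{k}{2\sin^2\theta_j}\geq\frac k2 .
\end{equation*}
In the $j$-th cluster we have $\ell_j(x)^2=1+O(k^3w)$, by \eqref{eq:gaps}. By \eqref{eq:twosums}, the eigenvalues with $|x|\geq 2.1$ contribute $O(n/k^2)$, and the remaining ones outside this cluster contribute $O(e/(kw)^2)=O(n/k^6)$. Therefore
\begin{equation}\label{eq:Njsum}
\sum_x\ell_j(x)^2=N_j+O(n/k^2).
\end{equation}
For the integral, write $\frac1\pi\rho(\theta)\,\d\theta=\kappa(x)\,\d\mu(x)$, where
\begin{equation*}
x=2\cos\theta,\qquad \d\mu=\frac2\pi\sin^2\theta\,\d\theta,\qquad \kappa(x)=\frac{q(q+1)}{(q+1)^2-qx^2}.
\end{equation*}
The function $\kappa$ is smooth on $[-2,2]$, and $V$ is the orthonormal polynomial of degree $k-1$ for $\mu$. Gauss--Chebyshev quadrature and orthogonality give
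\begin{equation*}
\int\ell_j^2\,\d\mu=\frac{2\sin^2\theta_j}{k},\qquad \int(x-x_j)\,\ell_j^2\,\d\mu=0,\qquad \int(x-x_j)^2\ell_j^2\,\d\mu\leq\frac4{k^2}.
\end{equation*}
Expanding $\kappa$ about $x_j$, we find $\int\ell_j^2\kappa\,\d\mu=\rho(\theta_j)/k+O(k^{-2})$. Together with \eqref{eq:trace} and \eqref{eq:Njsum}, this proves \eqref{eq:Nj}. \qed

\subsection{Proof of Theorem \ref{thm:pair}}
List the eigenvalues of multiplicity at most $\nu$, with repetitions. Consider the product of $\lambda-\lambda'$ over all ordered pairs of entries of the list with $\lambda\neq\lambda'$. It is a non-zero algebraic integer, and it is rational because the list is Galois invariant. Hence
\begin{equation}\label{eq:disc}
0\leq \sum_{\lambda\neq\lambda'}\log|\lambda-\lambda'|\leq \frac{L^2}{2}\log q+\sum_{\lambda\neq\lambda'}\log|x-x'|.
\end{equation}
We split the last sum into three parts. Pairs which contain a stray eigenvalue contribute at most $O(Ln/k^4)=O(L^2/k)$. A pair from two different clusters $i$ and $j$ contributes at most $\log|x_i-x_j|+k^2w$, by \eqref{eq:gaps}. Finally, there are at least $\sum_jL_j^2-\nu L$ pairs with $\lambda\neq\lambda'$ in a common cluster, and each contributes at most $\log 2w<0$. Since $|\log 2w|\ll k$, we get
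\begin{equation}\label{eq:split}
\sum_{\lambda\neq\lambda'}\log|x-x'|\leq \sum_{i\neq j}L_iL_j\log|x_i-x_j|+(\log 2w)\sum_jL_j^2+O\left(\frac{L^2}{k}+\nu Lk\right).
\end{equation}

To bound the first term on the right, let $\sigma$ be the measure which spreads the mass $L_j$ uniformly over $[x_j-k^{-3},x_j+k^{-3}]$, for each $j$. It is supported in $[-2,2]$, an interval of logarithmic capacity $1$. Thus, using \eqref{eq:gaps},
\begin{equation}\label{eq:energy}
0\geq\iint\log|x-y|\,\d\sigma(x)\,\d\sigma(y)=\sum_{i\neq j}L_iL_j\log|x_i-x_j|+\left(\log\frac{2}{k^3}-\frac32\right)\sum_jL_j^2+O\left(\frac{L^2}{k}\right).
\end{equation}
By Lemma \ref{lem:clusters} we have $\sum_jL_j\geq 3L/4$, so $\Phi\geq 1/2$ by the Cauchy--Schwarz inequality. Combining \eqref{eq:disc}, \eqref{eq:split} and \eqref{eq:energy}, and dividing by $\sum_jL_j^2=\Phi L^2/k$, we arrive at
\begin{equation*}
-2\log w\leq \frac{k\log q}{\Phi}+O\left(\log k+\frac{\nu k^2}{L}\right).
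\end{equation*}
The left-hand side is at least $(k-1)\log q-\log(e+1)-4\log k$, and the theorem follows. \qed

\subsection{Proof of Corollary \ref{cor:power}}
We may assume (A), since the claimed exponent is less than $1/2$. Let $\nu=o(n/k)$ be the largest multiplicity, so that $L=n$ and $L_j=N_j$. By \eqref{eq:Nj} and \eqref{eq:rho},
\begin{equation*}
\Phi\to\frac1\pi\int_0^\pi\rho(\theta)^2\,\d\theta=1+\frac{(q-1)^2}{2(q^2-1)}=\frac{3d-2}{2d}.
\end{equation*}
The result now follows from Theorem \ref{thm:pair}, because $\log M=k\log q+O(1)$. \qed

\section{The Dimension of the Space \texorpdfstring{$\mathcal W_\eps$}{W}}

\subsection{Proof of Theorem \ref{thm:upper}}
Set
\begin{equation*}
\delta:=\frac{\eps}{100},\qquad c_\eps:=\frac{\delta^2}{24},\qquad S:=\left\lceil\frac{4\log k}{\delta}\right\rceil,\qquad m_*:=\left\lfloor\frac{(1-\eps)k}{2}\right\rfloor,
\end{equation*}
as well as $v:=2k^2w<1$ and $Z:=2qk^{12}(e+1)$. From $n\geq 2q^{k-1}$ and the hypothesis on $e$, we have for large $k$ that
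\begin{equation}\label{eq:Z}
k^4v^2\leq Zq^{-k}\qquad\text{and}\qquad Z^S\leq q^{\delta k}.
\end{equation}

We begin by constructing the rational approximations. Fix a generator $\xi=\xi_P(m)$, with $1\leq m\leq m_*$. Each root of $P$ can be written as $\lambda=2\sqrt q\cos\theta_\lambda$, with $\theta_\lambda=\theta_{j(\lambda)}+t_\lambda\in(0,\pi)$. By \eqref{eq:gaps}, we have $\sin\theta\geq 1/k$ for $\theta$ between $\theta_\lambda$ and $\theta_{j(\lambda)}$, and so $|t_\lambda|\leq kw$. Consider the function of a real variable
\begin{equation*}
F(y):=\sum_{P(\lambda)=0}2\cos\big(2m\theta_{j(\lambda)}+2(m+yk)\,t_\lambda\big).
\end{equation*}
It satisfies $F(-m/k)=\xi$, and $|F^{(i)}(y)|\leq 2k^2v^i$ for all $i\geq 0$. At an integer $l$, since $2lk\theta_j\in2\pi\Z$, we have
\begin{equation}\label{eq:Fl}
F(l)=\sum_{P(\lambda)=0}2\cos\big(2(m+lk)\,\theta_\lambda\big)\in q^{-|m+lk|}\,\Z .
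\end{equation}
Here we used that, for $r\in\Z$, the quantity $2\cos 2r\theta_\lambda$ is a polynomial of degree $|r|$ in $\lambda^2/q$ with integer coefficients.

For $0\leq s\leq S$, let $\xi^{[s]}$ be the value at $y=-m/k$ of the polynomial of degree at most $2s$ which interpolates $F$ at the integers $-s,\ldots,s$. Since $|y|<1$, we have $\prod_{|l|\leq s}|y-l|\leq (s!)^2\leq(2s+1)!$, and the remainder formula for Lagrange interpolation gives
\begin{equation}\label{eq:approx}
|\xi-\xi^{[s]}|\leq 2k^2v^{2s+1}.
\end{equation}
The coefficient of $F(l)$ in $\xi^{[s]}$ is $\prod_{l'\neq l}(y-l')/(l-l')$. Its denominator divides $k^{2s}(s+l)!\,(s-l)!$, and hence divides $k^{2s}(2s)!$. By \eqref{eq:Fl},
\begin{equation}\label{eq:denominators}
\xi^{[s]}\in Q_s^{-1}\Z,\qquad\text{where}\qquad Q_s:=(2s)!\,k^{2s}q^{sk+m_*}.
\end{equation}
These denominators do not depend on the generator, and $Q_{s-1}$ divides $Q_s$. Moreover, using $(2s)!\leq k^{2s}$ and \eqref{eq:Z}, we have for $1\leq s\leq S$ that
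\begin{equation}\label{eq:digit}
Q_s\,v^{2s-1}\leq k^2\,(k^4v^2)^{s-1/2}\,q^{sk+m_*}\leq Z^sq^{k/2+m_*}\leq q^{(1-\eps/2+\delta)k}.
\end{equation}

Now choose a basis $\xi_1,\ldots,\xi_h$ of $\mathcal W_\eps$ among the generators, so that $h\leq D\leq k/2$. Put
\begin{equation*}
Y:=q^{k(S-1)/D}\qquad\text{and}\qquad B:=\frac{Y}{4k^3}.
\end{equation*}
We have $\log Y\geq 2(S-1)\log 2\geq S$, whence $Y^\delta\geq k^4$. Since $\varphi(k)\gg k/\log k$, we also have $\log Y\ll\log^2k$. Therefore
\begin{equation}\label{eq:Y}
B\geq Y^{1-\delta}\qquad\text{and}\qquad 3Y\leq q^{\delta k}.
\end{equation}
To each integer vector $(a_1,\ldots,a_h)\in[0,B]^h$ we associate the numbers
\begin{equation*}
\beta:=\sum_{i=1}^ha_i\,\xi_i\qquad\text{and}\qquad \beta^{[s]}:=\sum_{i=1}^ha_i\,\xi_i^{[s]}.
\end{equation*}
We count the values taken by $\beta^{[S]}$ in two ways.

On the one hand, $|\beta^{[0]}|\leq Y/2$, and \eqref{eq:approx} gives $|\beta-\beta^{[s]}|\leq Yv^{2s+1}/2$. Hence $\beta^{[s]}-\beta^{[s-1]}$ is an element of $Q_s^{-1}\Z$ of modulus at most $Yv^{2s-1}$. By \eqref{eq:denominators}, \eqref{eq:digit} and \eqref{eq:Y}, the number of values of $\beta^{[S]}$ is at most
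\begin{equation}\label{eq:count}
(YQ_0+1)\prod_{s=1}^S\big(2YQ_sv^{2s-1}+1\big)\leq q^{(1-\eps/2+2\delta)k(S+1)}.
\end{equation}

On the other hand, different vectors give different values of $\beta^{[S]}$. Indeed, suppose that two different vectors give the same value. The difference of the corresponding numbers $\beta$ is a non-zero algebraic integer in a field of degree $D$, and all of its conjugates have modulus at most $Y$. By \eqref{eq:Z}, its own modulus is at most
\begin{equation*}
Yv^{2S+1}<YZ^Sq^{-kS}\leq Yq^{-k(S-1)}=Y^{1-D}.
\end{equation*}
Its norm then has modulus less than $1$, which is impossible.

It follows that $B^h$ does not exceed the right-hand side of \eqref{eq:count}. Taking logarithms and using \eqref{eq:Y}, we conclude that
\begin{equation*}
\frac hD\leq \frac{S+1}{S-1}\cdot\frac{1-\eps/2+2\delta}{1-\delta}\leq 1-\frac\eps3
\end{equation*}
for all large $k$. \qed

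\subsection{Proof of Theorem \ref{thm:lower}}
Let $L\leq\eta n$ be the number of light eigenvalues, and let $L_j$ of them lie in the $j$-th cluster. Put $z_j:=k(N_j-L_j)/n$ for $1\leq j\leq k-1$, and $z_0:=0$. For a non-zero residue $m$ modulo $k$, define
\begin{equation*}
\Xi(m):=\frac1k\sum_{j=0}^{k-1}2z_j\cos\frac{2\pi mj}{k}\qquad\text{and}\qquad R(m):=\frac1k\sum_{j=0}^{k-1}2\rho(\theta_j)\cos\frac{2\pi mj}{k}.
\end{equation*}
If $\nu_P$ is the common multiplicity of the roots of $P$ as eigenvalues, then $\Xi(m)=\frac1n\sum_{P\in\mathcal P}\nu_P\,\xi_P(m)$. From \eqref{eq:rho} we have the explicit expression
\begin{equation}\label{eq:R}
R(m)=-(q-1)\sum_{\substack{l\in\Z\\ l\equiv m\ (\mathrm{mod}\ k)}}q^{-|l|}.
\end{equation}
By \eqref{eq:Nj}, we have $z_j-\rho(\theta_j)=-kL_j/n+O(1/k)$ and $kL_j/n\ll1$. Parseval's identity therefore gives
\begin{equation}\label{eq:parseval}
\sum_{m=1}^{k-1}|\Xi(m)-R(m)|^2\leq\frac4k\sum_{j=0}^{k-1}|z_j-\rho(\theta_j)|^2\ll\eta+k^{-2}.
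\end{equation}

Let $K:=k/b$. Let $I\subset\Z/k\Z$ be the set of residues of the integers in the open interval $\big((1-\eps)k/2,\,(1+\eps)k/2\big)$, and set
\begin{equation*}
\mathcal M:=\big(U_k\cup\{bu:u\in U_K\}\big)\setminus I\ \subset\ \Z/k\Z .
\end{equation*}
Denote by $\mathcal V$ the space of even real functions on $U_k$, which has dimension $D$. All norms of functions below are $\ell^2$ norms with respect to counting measure. Define two linear maps $T,\widetilde T:\mathcal V\to\R^{\mathcal M}$ by
\begin{equation*}
T\psi(m):=\sum_{a\in U_k}R(am)\,\psi(a)\qquad\text{and}\qquad \widetilde T\psi(m):=\sum_{a\in U_k}\Xi(am)\,\psi(a).
\end{equation*}
For $m\in\mathcal M$ we have $\Xi(m)\in\mathcal W_\eps$. Any rational linear relation among these numbers also holds among their conjugates $\Xi(am)$, for each $a\in U_k$. Consequently,
\begin{equation}\label{eq:rank}
\dim_\Q\mathcal W_\eps\geq\operatorname{rank}\widetilde T .
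\end{equation}
For a fixed $m\in\mathcal M$, the map $a\mapsto am$ on $U_k$ is at most $b$-to-one and never takes the value $0$. Since $|\mathcal M|\leq 4D$, it follows from \eqref{eq:parseval} that the Hilbert--Schmidt norm satisfies
\begin{equation}\label{eq:HS}
\|T-\widetilde T\|_{\mathrm{HS}}^2\ll(\eta+k^{-2})\,D .
\end{equation}

The map $T$ does not depend on the graph. In Lemma \ref{lem:T} of the appendix, we show that there is a subspace $\mathcal V_0\subset\mathcal V$ of dimension at least $(1-\eps/4-o(1))D$ on which $\|\psi\|\ll\|T\psi\|$. Each member $\psi$ of an orthonormal basis of $\mathcal V_0\cap\ker\widetilde T$ then satisfies $\|(T-\widetilde T)\psi\|\gg1$. By \eqref{eq:HS}, this intersection has dimension $O((\eta+k^{-2})D)$, so
\begin{equation*}
\operatorname{rank}\widetilde T\geq\left(1-\frac\eps4-O(\eta)-o(1)\right)D .
\end{equation*}
The implied constant does not depend on $\eta$. Choosing $\eta$ small enough and applying \eqref{eq:rank}, we obtain the theorem. \qed

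\section{Bounding the Excess}

\subsection{Proof of Theorem \ref{thm:main}}
Let $g=2k$, where $k$ is a large multiple of $b$, and let $G$ be a $d$-regular graph of girth at least $g$ with excess $e=e(d,g)$. Put $\eps=1/(2b)$. It suffices to show that
\begin{equation}\label{eq:contradiction}
\log(e+1)\leq \frac{c_\eps\,k}{\log k}
\end{equation}
leads to a contradiction.

If \eqref{eq:contradiction} holds, then so does (A). Comparing Theorems \ref{thm:upper} and \ref{thm:lower}, we see that the number $L$ of light eigenvalues exceeds $\eta n$. These cannot be evenly shared among the clusters, because $\rho$ vanishes at $\theta=0$. To be precise, let $\alpha:=\sqrt{\eta/600}$. By \eqref{eq:Nj} and the bound $\rho(\theta)\leq12\theta^2$,
\begin{equation*}
\sum_{j\leq\alpha k}L_j\leq\sum_{j\leq\alpha k}N_j\leq 120\,\alpha^3n+O\left(\frac nk\right)\leq\frac{\alpha L}{5}+O\left(\frac nk\right).
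\end{equation*}
Taking the stray eigenvalues into account, we find that at least $(1-\alpha/4)L$ light eigenvalues lie in the clusters with $j>\alpha k$. There are at most $(1-\alpha)k$ such clusters. With $\nu=n/k^2$, the Cauchy--Schwarz inequality thus gives
\begin{equation*}
\frac1\Phi\leq\frac{1-\alpha}{(1-\alpha/4)^2}\leq 1-\frac\alpha2 .
\end{equation*}
Since $\nu k^2/L\leq1/\eta$, Theorem \ref{thm:pair} yields
\begin{equation*}
\log(e+1)\geq\frac\alpha2\,k\log q-O(\log k),
\end{equation*}
which contradicts \eqref{eq:contradiction} when $k$ is large. \qed

\subsection{Proof of Corollary \ref{cor:almostall}}
Fix $X\geq5$, and apply Theorem \ref{thm:main} to each prime $b\in[5,X]$. Since $\omega(g)\to\infty$, the claimed inequality holds for all large $g=2k$ such that $k$ has a prime factor in $[5,X]$. Hence the set of $k$ for which it fails has upper density at most $\prod_{5\leq p\leq X}(1-1/p)$, where $p$ runs over primes. This tends to $0$ as $X\to\infty$. \qed

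\section{Appendix}
We keep the notation of the proof of Theorem \ref{thm:lower}. In particular, $\varphi(b)\geq4$, $k=bK$ and $\eps=1/(2b)$.

\begin{lemma}\label{lem:T}
There is a subspace $\mathcal V_0\subset\mathcal V$ of codimension at most $(\eps/4+o(1))D$, as $k\to\infty$, such that $\|\psi\|\ll\|T\psi\|$ for all $\psi\in\mathcal V_0$.
\end{lemma}

\begin{proof}
For a function $\psi$ on $U_k$, let $\Pi\psi$ be the function on $U_K$ obtained by summing $\psi$ over each residue class modulo $K$. Then $\|\Pi\psi\|\leq\sqrt b\,\|\psi\|$. For $\psi\in\mathcal V$, formula \eqref{eq:R} gives
\begin{align}
T_1\psi(u)&:=\sum_{a\in U_k}R(au)\,\psi(a)=-2(q-1)\sum_{\substack{l\geq1\\ (l,k)=1}}q^{-l}\,\psi(lu^{-1}) &&(u\in U_k),\label{eq:T1}\\
T_b\psi(u)&:=\sum_{a\in U_k}R(abu)\,\psi(a)=-2(q-1)\sum_{\substack{l\geq1\\ (l,K)=1}}q^{-bl}\,(\Pi\psi)(lu^{-1}) &&(u\in U_K).\label{eq:Tb}
\end{align}
The vector $T\psi$ consists of the values $T_1\psi(u)$ with $u\notin I$, and the values $T_b\psi(u)$ with $bu\notin I$.

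In both series, the maps $u\mapsto lu^{-1}$ are permutations, and the term $l=1$ dominates. For \eqref{eq:T1}, this is because $\sum_{l\geq2}q^{-l}\leq q^{-1}$ and the term $l=b$ is absent. The triangle inequality therefore gives
\begin{equation}\label{eq:dominant}
\|T_1\psi\|\geq q^{-b}\|\psi\|\qquad\text{and}\qquad\|T_b\psi\|\geq q^{-b}\|\Pi\psi\|.
\end{equation}
Summing \eqref{eq:T1} over a residue class modulo $K$ replaces $\psi$ by $\Pi\psi$ on the right-hand side, so we also have
\begin{equation}\label{eq:push}
\|\Pi T_1\psi\|\leq2\,\|\Pi\psi\|.
\end{equation}

Let $J:=\{u\in U_K:bu\in I\}$, and let $\mathcal V_0$ be the space of $\psi\in\mathcal V$ for which $T_b\psi$ vanishes on $J$. The set $J$ consists of the units modulo $K$ in an interval of length $\eps K$ centered at $K/2$. By M\"obius inversion and the inequality $\varphi(k)\geq\varphi(b)\varphi(K)$,
\begin{equation*}
|J|=\eps\,\varphi(K)+O(\tau(K))\leq\left(\frac\eps4+o(1)\right)\varphi(k).
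\end{equation*}
Since $T_b\psi$ is even and $J$ is a union of pairs $\{u,-u\}$ with $u\neq -u$, the codimension of $\mathcal V_0$ is at most $|J|/2\leq(\eps/4+o(1))D$.

Finally, let $\psi\in\mathcal V_0$. Then $\|T_b\psi\|\leq\|T\psi\|$, so \eqref{eq:dominant} and \eqref{eq:push} give $\|\Pi T_1\psi\|\leq2q^b\|T\psi\|$. Write $T_1\psi=f_0+f_1$, where $f_0$ is supported on $I$ and $f_1$ vanishes on $I$. We have $\|f_1\|\leq\|T\psi\|$. The interval defining $I$ has length $\eps k=K/2$, so reduction modulo $K$ is injective on $I$, and
\begin{equation*}
\|f_0\|=\|\Pi f_0\|\leq\|\Pi T_1\psi\|+\sqrt b\,\|f_1\|\leq\big(2q^b+\sqrt b\,\big)\|T\psi\| .
\end{equation*}
By \eqref{eq:dominant}, we conclude that $\|\psi\|\leq q^b\|T_1\psi\|\leq q^b\big(1+\sqrt b+2q^b\big)\|T\psi\|$.
\end{proof}

\end{document}
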